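\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Def}[subsubsection]{Definition}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\cA}{\mathcal A}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}
\nc{\cL}{\mathcal L}\nc{\cM}{\mathcal M}\nc{\cO}{\mathcal O}
\nc{\cQ}{\mathcal Q}\nc{\cS}{\mathcal S}
\nc{\CC}{\mathbb C}\nc{\LL}{\mathbb L}\nc{\DD}{\mathbb D}\nc{\bA}{\mathbb A}
\nc{\Qlb}{\bar{\mathbb Q}_\ell}
\nc{\Bun}{\on{Bun}}\nc{\Bunb}{\overline{\on{Bun}}}
\nc{\Shv}{\on{Shv}}\nc{\Dmod}{\on{Dmod}}\nc{\D}{\on{D}}
\nc{\Rep}{\on{Rep}}\nc{\Res}{\on{Res}}\nc{\Loc}{\on{Loc}}
\nc{\LocSys}{\on{LocSys}}\nc{\QCoh}{\on{QCoh}}\nc{\IndCoh}{\on{IndCoh}}
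\nc{\Nilp}{\on{Nilp}}\nc{\Hom}{\on{Hom}}\nc{\RHom}{\on{RHom}}
\nc{\End}{\on{End}}\nc{\RG}{\on{R\Gamma}}\nc{\colim}{\operatorname*{colim}}
\nc{\ev}{\on{ev}}\nc{\Whit}{\on{Whit}}\nc{\Aut}{\on{Aut}}\nc{\Gr}{\on{Gr}}
\nc{\GL}{\on{GL}}\nc{\SL}{\on{SL}}\nc{\GSp}{\on{GSp}}\nc{\Sym}{\on{Sym}}
\nc{\Spec}{\on{Spec}}\nc{\id}{\on{id}}\nc{\pr}{\on{pr}}
\nc{\Hl}{\mathrm H^{\leftarrow}}\nc{\Hr}{\mathrm H^{\rightarrow}}
\nc{\temp}{\mathrm{temp}}\nc{\dR}{\mathrm{dR}}\nc{\triv}{\mathrm{triv}}
\nc{\iso}{\,\widetilde\to\,}
\nc{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the kernels of the geometric Langlands functoriality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G,H$ be reductive groups and $X$ a smooth projective curve of genus at least two. To any homomorphism $\check G\to\check H$ we attach an $\ell$-adic complex on $\Bun_G\times\Bun_H$ with constructible cohomology sheaves, which realizes the geometric Langlands functoriality and respects the Whittaker normalization. The ground field is $\CC$, or has characteristic $p$ outside a finite set depending only on the root data. Along the way we give a spectral description of the tempered $\ell$-adic sheaves on $\Bun_G$ in characteristic $p$, with no condition on their singular support. They form a symmetric monoidal category, whose product is given by a constructible multiplication kernel.
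\end{abstract}
\maketitle

\section{Introduction}

\ssec{} Fix a smooth projective connected curve $X$ of genus $\ge 2$ over an algebraically closed field $k$. This paper has two goals.
\begin{itemize}
\item[i)] For an arbitrary homomorphism of Langlands dual groups, we realize the unramified geometric Langlands functoriality by a constructible kernel.
\item[ii)] We describe spectrally all the tempered $\ell$-adic sheaves on $\Bun_G$ in characteristic $p$, whatever their singular support. This is what allows us to control the kernel in characteristic $p$.
\end{itemize}

\sssec{} Let $G,H$ be connected reductive groups over $k$, and $\kappa:\check G\to\check H$ a homomorphism. In (\cite{L}, Sections~1.1 and 2.1) Lysenko states the expectation that the functoriality for $\kappa$ comes from a complex $\cM$ on $\Bun_G\times\Bun_H$. In his setting $\cM$ has constructible cohomology sheaves, is locally bounded above, and the two actions of $\Rep(\check H)$ on it by Hecke functors agree. It gives a straight functor $F_H$ from sheaves on $\Bun_G$ to sheaves on $\Bun_H$, and a backward functor $F_G$. Related expectations appear in \cite{FN, LL} and, for functions, in L.~Lafforgue's program \cite{La}.

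The examples in \cite{L} are the geometric Eisenstein series \cite{BG} and the geometric theta-lifting \cite{L1}. The latter yields the automorphic sheaves for $\GSp_4$. Both examples depend on geometry which is special to the pair $(G,H)$.

Our main result, Theorem~\ref{Thm_kernel}, provides such a kernel $\cM_\kappa$ for every $\kappa$. It applies for instance to $\Sym^n:\GL_2\to\GL_{n+1}$, to tensor products, and to exceptional groups. The backward functor sends the Whittaker sheaf of $H$ to that of $G$, as was shown for some theta-liftings in \cite{LL}. This normalization determines the functor on tempered sheaves, and the kernels compose as the homomorphisms do.

\sssec{} The known forms of the geometric Langlands equivalence do not provide this. The de Rham equivalence \cite{GLC} gives a kernel which is a complex of $D$-modules, a priori not holonomic. In characteristic $p$, Gaitsgory and Raskin \cite{GR} describe the category $\Shv_{\Nilp}(\Bun_G)$ in terms of a union of connected components of the stack $\LocSys^{restr}_{\check G}$ of \cite{AGKRRV}. By \cite{O}, all the components occur when $p$ is large. These theorems concern only sheaves with nilpotent singular support, and the kernels they lead to are infinite direct sums indexed by semisimple local systems. A constructible kernel is of a different nature: for $G=H=\GL_1$ and $\kappa=\id$ it is the constant sheaf on the diagonal.

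\sssec{} So we need a spectral theory without the condition of nilpotence. We define a symmetric monoidal category $\cQ_G$ in terms of $\check G$ and a lift of $X$ to characteristic zero. Roughly, it is obtained by taking nearby cycles of the structure sheaf of the stack of de Rham local systems. Theorem~\ref{Thm_spectral} identifies the tempered sheaves on $\Bun_G$ with a direct factor of $\cQ_G$, and says which factor it is. Moreover, the category of all compact sheaves on $\Bun_G$, tempered or not, embeds fully faithfully in $\cQ_G$.

One gets a commutative convolution of tempered sheaves on $\Bun_G$, generalizing the convolution on the Picard stack. Its kernel on $\Bun_G^3$ is constructible (Corollary~\ref{Cor_mult}). This gives, for any group in the unramified case, a multiplication kernel of the sheaf-theoretic kind sought by Kontsevich and Odesskii (\cite{KO}, Sections~1.2 and 1.4).

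\sssec{} Our main inputs are the de Rham equivalence and the acyclicity theorems of \cite{GR}. The idea of passing to characteristic $p$ by nearby cycles is due to \cite{GR}, and Theorem~\ref{Thm_spectral} is modelled on their result. Our kernel is a geometric Whittaker expansion, in the spirit of Beilinson's spectral projector (\cite{AGKRRV}, Section~15). The use of the derived Satake category to extract the tempered part comes from \cite{AG, Be}.

We add two arguments. First, a Koszul resolution approximates the Whittaker expansion by finite ones, with an error that goes to cohomological degree $-\infty$. This gives constructibility. Second, we deal with the fact that nearby cycles need not commute with integration over $\Bun_G$. We show that the defect is a direct summand of the unit of $\cQ_G$. An indecomposability argument then shows that it does not affect the kernel.

\sssec{} We leave two questions open. The setting of \cite{L} allows an additional $\SL_2$ of Arthur, and we treat only the case where it maps trivially. Also, in characteristic $p$ we do not prove that the direct factor in Theorem~\ref{Thm_spectral} is the whole of $\cQ_G$. For large $p$ we show that the complementary factor vanishes at every $\ell$-adic local system.

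\sssec{Organization} The two theorems are formulated in Section~\ref{Sect_results}. Section~\ref{Sect_appl} applies them to Hecke eigen-sheaves and to the multiplication kernel. The theorems are proved in Section~\ref{Sect_proofs}, using two calculations from Appendix~\ref{App}.

\ssec{Notation}

\sssec{} We assume that either $k=\CC$, or $k$ has characteristic $p>2$ and cardinality at most that of $\CC$. In the second case $\ell\ne p$, and for each group considered $p$ satisfies the standing assumptions of \cite{GR}, namely those of (\cite{AGKRRV}, Sections~14.4.1 and D.1.1). They enter only through the results we quote. Say that $p$ is \emph{large for $G$} if, in addition, it is very good for $G$ and does not divide the order of the Weyl group. For a given root datum, all but finitely many primes are large.

\sssec{} For a scheme $S$ of finite type, $\Shv(S)$ is the DG-category of ind-constructible $\Qlb$-sheaves. For an algebraic stack it is the limit of these categories over the \emph{charts}, that is, smooth maps $u:U\to S$ from affine schemes. It is compactly generated by the objects $u_!F$, where $F$ is constructible and $u$ runs through any atlas. Degrees refer to the perverse t-structure. As in \cite{L}, $\D^{\prec}(S)$ consists of the complexes whose restriction to each chart is bounded above and has constructible cohomology sheaves.

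For $K\in\Shv(\Bun_G\times S)$ and $K'\in\Shv(\Bun_G\times S')$, write $\pair{K}{K'}\in\Shv(S\times S')$ for the $!$-direct image of $K\otimes K'$ along $\Bun_G$. Let $\delta\in\Shv(\Bun_G\times\Bun_G)$ be the $!$-direct image of $\Qlb$ under the diagonal, so $\pair{\delta}{K}\iso K$. For a chart $U$ of $\Bun_G$, the restriction $\delta_U$ of $\delta$ to $\Bun_G\times U$ is compact.

\sssec{} For a finite set $I$ and $V\in\Rep(\check G^I)$ we have the Hecke functors
$$
\Hl_G(V,\cdot),\ \Hr_G(V,\cdot):\Shv(\Bun_G\times S)\to\Shv(\Bun_G\times S\times X^I).
$$
We normalize them so that the trivial representation acts by $K\mapsto K\boxtimes\Qlb$. They are transposes of each other for $\pair{\cdot}{\cdot}$, and differ by the Chevalley involution. For a map $I\to J$, the pull-back under $X^J\to X^I$ corresponds to the restriction under $\check G^J\to\check G^I$. A collection of isomorphisms indexed by $(I,V)$ is called \emph{natural} if it is functorial in $V$ and compatible with the maps $I\to J$, up to coherent homotopy. We fix $x\in X$. For $V\in\Rep(\check G)$, write $V_x*K$ for the restriction of $\Hr_G(V,K)$ to $x$.

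\sssec{} Fix a Borel subgroup $B=TN$ of $G$ and a square root of the canonical bundle $\Omega$. Let $\Bun_N^{\Omega}$ be the fibre of $\Bun_B\to\Bun_T$ over the $T$-torsor induced from $\Omega^{1/2}$ by the sum of the positive coroots. The $r$ simple roots give a map $\Bun_N^\Omega\to\bA^r$. Let $\cL_\psi$ be the Artin--Schreier sheaf on $\bA^r$ attached to the sum of the coordinates. The \emph{Whittaker sheaf} $W=W_G$ is the $!$-direct image to $\Bun_G$ of the pull-back of $\cL_\psi$. It is compact. It can be defined without $\cL_\psi$, and so makes sense in characteristic zero and in mixed characteristic. It is denoted $\on{Poinc}^{\on{Vac}}_!$ in (\cite{GR}, Section~1.1). Set $\Whit(K)=\pair{W}{K}$.

\section{Spectral description and geometric Langlands functoriality}
\label{Sect_results}

\ssec{The category of Hecke functors}

\sssec{} We use the category $\Rep(\check G)_{\on{Ran}}$ of (\cite{AGKRRV}, Section~11), with parameters in a stack $S$. It is the colimit
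\begin{equation}
\label{def_A}
\cA_G(S)=\colim_{I\to J}\ \Rep(\check G^I)\otimes\Shv(X^J\times S)
\end{equation}
over the twisted arrow category of finite sets. The transition functors are restrictions of representations and direct images under the proper maps $X^J\to X^{J'}$. For $V\in\Rep(\check G^J)$ and $F\in\Shv(X^J\times S)$, write $[V,F]$ for the corresponding object. Call it \emph{elementary} if $V$ is finite-dimensional and $F$ is constructible. If $S$ is a scheme, the elementary objects are compact generators. Inverse images, $!$-direct images and tensor products with sheaves on $S$ act on (\ref{def_A}) term by term. So do the Hecke functors and $\pair{\cdot}{K}$ when $S=\Bun_G$.

The disjoint union of finite sets gives products $\cA_G(S)\times\cA_G(S')\to\cA_G(S\times S')$, denoted $b\cdot b'$. Thus $\cA_G=\cA_G(\Spec k)$ is symmetric monoidal. It is rigid (\emph{loc.cit.}), so its elementary objects are dualizable. The formula
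$$
[V,F]*K=\pr_!(F\otimes\Hr_G(V,K)),
$$
where $\pr$ is the projection along $X^J$, defines an action
$$
\cA_G(S)\times\Shv(\Bun_G\times S')\to\Shv(\Bun_G\times S\times S').
$$
Let $\cE_V=[V,\triangle_*\Qlb]\in\cA_G(X^J)$, where $\triangle$ is the diagonal of $X^J$. Then naturally
\begin{equation}
\label{taut}
\cE_V*K\iso\Hr_G(V,K),\qquad \pr_!(F\otimes\cE_V)\iso[V,F].
\end{equation}

\sssec{} A homomorphism $\kappa:\check G\to\check H$ gives a restriction functor $\kappa^*:\cA_H(S)\to\cA_G(S)$. A $\check G$-local system $\sigma$ on $X$ gives a functor
$$
\ev_\sigma:\cA_G(S)\to\Shv(S),\qquad [V,F]\mapsto\pr_!(F\otimes V_\sigma).
$$
Both respect products, and $\ev_\sigma\kappa^*=\ev_{\kappa\sigma}$.

\begin{Def} An object of $\Shv(\Bun_G\times S)$ is tempered if it lies in the full subcategory generated under colimits by $\cA_G(S)*W$. Write $K\mapsto K^{\temp}$ for the right adjoint to the inclusion of this subcategory.
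\end{Def}

Over $\CC$ this agrees with the notion of \cite{AG}, by (\cite{FR}, Theorem~B).

\ssec{Spectral description}

\sssec{}
\label{Sect_R}
First let $k=\CC$, and fix an isomorphism $\Qlb\iso\CC$. Let $\LocSys_{\check G}$ be the derived stack of de Rham local systems, and $\cA_G^{\dR}$ the version of $\cA_G$ for $D$-modules. The universal local system gives a symmetric monoidal functor $\Loc:\cA_G^{\dR}\to\QCoh(\LocSys_{\check G})$, whose right adjoint $\Loc^R$ is fully faithful. Set
$$
R=R_G=\Loc^R(\cO).
$$
This is an idempotent algebra: the unit induces $R\iso R\cdot R$. By Lemma~\ref{Lm_C} below, it lies in the full subcategory $\cA_G\subset\cA_G^{\dR}$.

In characteristic $p$, we lift $X$ to the Witt vectors of $k$ and identify the geometric generic fibre with a complex curve. We let $R=R_G\in\cA_G$ be the nearby cycles of the above algebra, cf. Section~\ref{Sect_nearby}. It is again an idempotent algebra.

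In both cases $\ev_\sigma(R)\iso\Qlb$ for every $\sigma$. Let $\cQ_G(S)\subset\cA_G(S)$ be the full subcategory of objects $b$ for which $b\to R\cdot b$ is an isomorphism. The \emph{spectral category} $\cQ_G=\cQ_G(\Spec k)$ is symmetric monoidal with unit $R$. Its definition does not involve $\Bun_G$.

\begin{Thm}
\label{Thm_spectral}
i) The map $K\to R*K$ is an isomorphism for every $K\in\Shv(\Bun_G)$. So $\cQ_G$ acts on $\Shv(\Bun_G)$.

\smallskip\noindent
ii) There is a decomposition $R=e_G\oplus e'_G$ with $e_G\cdot e'_G=0$, such that the functor $b\mapsto b*W$ vanishes on $e'_G\cdot\cQ_G$ and induces an equivalence
$$
e_G\cdot\cQ_G\iso\Shv(\Bun_G)^{\temp}.
$$

\noindent
iii) There is $a=a_G\in\cQ_G(\Bun_G)$ with natural isomorphisms $\Hl_G(V,a)\iso\cE_V\cdot a$, such that $L=\pair{a}{\cdot}$ is the composition of $K\mapsto K^{\temp}$ with the inverse of this equivalence. The functor $L$ is fully faithful on the compact objects of $\Shv(\Bun_G)$.

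\smallskip\noindent
iv) If $k=\CC$ then $e_G=R$. In characteristic $p$, if the center of $G$ is connected, then $e_G$ is the smallest direct summand $e$ of $R$ with $\ev_{\triv}(e)\ne0$. Here $\triv$ is the trivial local system. If $p$ is large for $G$, then $e_G$ is the smallest direct summand $e$ of $R$ with $\ev_\sigma(e)\ne 0$ for all $\sigma$.
\end{Thm}

\ssec{Functoriality}

\sssec{} A complex $\cM\in\Shv(\Bun_G\times\Bun_H)$ defines functors $F_H$ and $F_G$. They are given by $\pair{\cM}{\cdot}$, where one integrates over $\Bun_G$ and over $\Bun_H$ respectively. We allow parameters $S$, and we omit the constant shifts used in \cite{L}.

\begin{Def}
\label{Def_Hecke}
A Hecke property of $\cM$ for $\kappa:\check G\to\check H$ is a natural collection of isomorphisms
$$
\beta_V:\Hl_H(V,\cM)\iso\Hr_G(\Res^\kappa V,\cM),\qquad V\in\Rep(\check H^I),
$$
such that $\beta_{V_1\boxtimes V_2}$ is obtained by iterating $\beta_{V_1}$ and $\beta_{V_2}$.
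\end{Def}

Naturality for the transposition of $\{1,2\}$ and for the map $\{1,2\}\to\{1\}$ gives the two diagrams required in (\cite{L}, Section~2.1). By transposition, $F_H$ commutes with the functors $\Hl(V,\cdot)$ and $F_G$ with the functors $\Hr(V,\cdot)$. Tensoring with a sheaf on $X^J\times S$ and integrating over $X^J$, one gets
\begin{equation}
\label{linear_F}
F_G(b*K)\iso\kappa^*b*F_G(K),\qquad b\in\cA_H(S).
\end{equation}

Here is our main result.

\begin{Thm}
\label{Thm_kernel}
Let $\kappa:\check G\to\check H$ be any homomorphism. Set
$$
\cM_\kappa=\kappa^*a_H*W_G\in\Shv(\Bun_G\times\Bun_H).
$$
i) The complex $\cM_\kappa$ lies in $\D^{\prec}(\Bun_G\times\Bun_H)$ and has a Hecke property for $\kappa$.

\smallskip
Assume in addition that $k=\CC$, or that the center of $G$ is connected, or that $p$ is large for $G$ and $H$. Then the following hold.

\smallskip\noindent
ii) One has $F_G(W_H)\iso W_G$, and $F_G(K^{\temp})\iso F_G(K)$ for $K\in\Shv(\Bun_H\times S)$. On tempered sheaves, $F_G$ corresponds to the symmetric monoidal functor
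$$
e_H\cdot\cQ_H\to e_G\cdot\cQ_G,\qquad b\mapsto e_G\cdot\kappa^*b.
$$

\noindent
iii) Let $\cM'$ be any complex with a Hecke property for $\kappa$, whose backward functor satisfies $F'_G(W_H)\iso W_G$. Then $F'_G(K^{\temp})\iso F_G(K)$ for $K\in\Shv(\Bun_H\times S)$. In particular, the Hecke property and the two isomorphisms of ii) determine $\cM_\kappa$ up to isomorphism.

\smallskip\noindent
iv) For any homomorphism $\kappa':\check H\to\check H'$ one has $\pair{\cM_\kappa}{\cM_{\kappa'}}\iso\cM_{\kappa'\kappa}$, the integration being over $\Bun_H$.
\end{Thm}

For $k=\CC$, part i) says that the kernel of the de Rham functoriality has regular holonomic cohomology modules. We use \cite{O} only in the assertions about large $p$. So it is not needed if the center of $G$ is connected, as for $\GL_n$, $\GSp_{2n}$ and adjoint groups.

\section{Applications}
\label{Sect_appl}

\ssec{Liftings of Hecke eigen-sheaves}

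\sssec{} A $\sigma$-Hecke eigen-sheaf is an object $K\in\Shv(\Bun_G)$ with natural isomorphisms $\Hl_G(V,K)\iso K\boxtimes V_\sigma$, compatible with iteration. By Theorem~\ref{Thm_spectral} iii), $\Aut_\sigma=\ev_\sigma(a_G)$ is such an object, and $\Whit(\Aut_\sigma)\iso\ev_\sigma(e_G)$. The latter is $\Qlb$ if $k=\CC$ or $p$ is large.

\begin{Cor}
\label{Cor_eigen}
Keep the assumptions of Theorem~\ref{Thm_kernel} ii). For any $K\in\Shv(\Bun_G)$ one has $\Whit(F_H(K))\iso\Whit(K)$. If $K$ is a $\sigma$-Hecke eigen-sheaf, then
$$
F_H(K)\iso\Whit(K)\otimes\Aut_{\kappa\sigma},
$$
and this is nonzero whenever $\Whit(K)\ne0$. If $k=\CC$ or $p$ is large for $G$ and $H$, then $F_H(\Aut_\sigma)\iso\Aut_{\kappa\sigma}\neq 0$ for every $\sigma$.
\end{Cor}
\begin{proof}
One has $\pair{W_H}{F_H(K)}\iso\pair{F_G(W_H)}{K}\iso\pair{W_G}{K}$. If $K$ is an eigen-sheaf, transposing the Hecke functors gives
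\begin{equation}
\label{pair_eigen}
\pair{b*W_G}{K}\iso\Whit(K)\otimes\ev_\sigma(b),\qquad b\in\cA_G(S).
\end{equation}
Take $b=\kappa^*a_H$.
\end{proof}

\ssec{The multiplication kernel}

\begin{Cor}
\label{Cor_mult}
For any $G$, the category $\Shv(\Bun_G)^{\temp}$ is symmetric monoidal with unit $W$. Its product is $K_1\star K_2=\pair{m}{K_1\boxtimes K_2}$ for a complex $m\in\D^{\prec}(\Bun_G^3)$. The composition of $m$ with itself is symmetric in its three inputs. If $K$ is a $\sigma$-Hecke eigen-sheaf, integration over the output variable gives
$$
\pair{m}{K}\iso\Whit(K)\otimes(\Aut_\sigma\boxtimes\Aut_\sigma).
$$
\end{Cor}
\begin{proof}
Transport the product of $e_G\cdot\cQ_G$. Then $K_1\star K_2=(L(K_1)\cdot L(K_2))*W$, so we may take $m=(a\cdot a)*W$. Its composition with itself is $(a\cdot a\cdot a)*W$. The last formula follows from (\ref{pair_eigen}).

It remains to see that $m$ is the kernel $\cM_\kappa$ for the diagonal $\kappa:\check G\to\check G\times\check G$. Over $\CC$ this follows from (\ref{M_spectral}) below, since the Langlands functor for $G\times G$ is the tensor square of that for $G$. In characteristic $p$ it follows by taking nearby cycles.
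\end{proof}

\section{Proofs}
\label{Sect_proofs}

Both theorems will be derived from the next proposition. By the \emph{Satake category} we mean the derived category of sheaves on the local Hecke stack at $x$. It acts on $\Shv(\Bun_G\times S)$ by convolution, extending the functors $V_x*$. Write $\mathbf 1$ for its unit.

\begin{Pp}
\label{Pp_U}
There is a bounded constructible object $\tau$ of the Satake category, placed in degrees $\le-2$, a morphism $\mathbf 1\to\tau$, and an object $a\in\cQ_G(\Bun_G)$ with the following properties. Let $t_n$ be the fibre of $\mathbf 1\to\tau^{*n}$, and set $t=\colim t_n$ and $L=\pair{a}{\cdot}$. Let $K\in\Shv(\Bun_G\times S)$.
\begin{itemize}
\item[U1)] The map $K\to R*K$ is an isomorphism.
\item[U2)] There are natural isomorphisms $\Hl_G(V,a)\iso\cE_V\cdot a$, compatible with iteration.
\item[U3)] One has $L(K)*W\iso t*K$ functorially in $K$.
\item[U4)] The map $t*K\to K$ is an isomorphism for tempered $K$. For any $K$, it becomes an isomorphism after applying $t_n*$ or $L$.
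\item[U5)] For $U$ in some atlas of $\Bun_G$, the object $L(t_n*\delta_U)\in\cQ_G(U)$ lies in the thick subcategory generated by the objects $R\cdot b$ with $b$ elementary.
\item[U6)] There is a map $L(W)\to R$ inducing an isomorphism $L(W)*W\iso R*W$. If $k=\CC$, this map is an isomorphism.
\end{itemize}
\end{Pp}

Convolution in the Satake category is t-exact. So we have the following property, which is used several times:
\begin{itemize}
\item[(F)] the functor $\tau^{*n}*$ is a finite extension of functors $V_x*(\cdot)[j]$, where $j\ge2n$ and $V$ is a finite-dimensional representation.
\end{itemize}

\ssec{Proof of Proposition~\ref{Pp_U} for $k=\CC$}

\sssec{} We use the following known results. The half-twist of \cite{GLC} is removed by our choice of $\Omega^{1/2}$. If necessary we compose with the Chevalley involution, so that the statements refer to the action $*$.
\begin{itemize}
\item[D1)] The right adjoint $\Loc^R$ is continuous and fully faithful. The action of $\cA_G^{\dR}$ on $\Dmod(\Bun_G)$ factors through $\Loc$. See (\cite{Ga}, Section~4.3 and Corollary~4.5.5) and (\cite{GLC}, Part~I, Section~1).
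\item[D2)] There is a $\QCoh(\LocSys_{\check G})$-linear equivalence
$$
\LL_G:\Dmod(\Bun_G)\iso\IndCoh_{\Nilp}(\LocSys_{\check G})
$$
sending $W$ to $\cO$ \cite{GLC}. So the functor $\cF\mapsto\cF*W$ on $\QCoh(\LocSys_{\check G})$ is fully faithful. Its right adjoint $K\mapsto\hat K$ is continuous and linear, and sends compact objects to coherent complexes.
\item[D3)] The stack $\LocSys_{\check G}$ is quasi-compact and quasi-smooth with affine stabilizers (\cite{AG}, Section~10). So $\RG(\LocSys_{\check G},\cdot)$ is continuous and of finite cohomological dimension \cite{DG}.
\item[D4)] The constructible Satake category is equivalent to the category of coherent complexes on $(0\times_{\check{\mathfrak g}}0)/\check G$. The perverse sheaves correspond to the representations of $\check G$ placed at the origin. See \cite{BF} and (\cite{AG}, Section~12). By (\cite{FR}, Theorem~B), the $D$-modules that are tempered in the sense of \cite{AG} are exactly those of the form $\cF*W$. In particular, convolution with a perfect complex sends any $D$-module to one of this form.
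\end{itemize}

\sssec{} The comparison with the classical topology and the Riemann--Hilbert correspondence embed $\Shv(S)$ in $\Dmod(S)$ as a full subcategory stable under colimits. This is compatible with the t-structures and the operations on sheaves.

The colimit (\ref{def_A}) is also the limit along the right adjoints of the transition functors. These adjoints are coinductions and $!$-inverse images, so they preserve the subcategories $\Shv$. Therefore $\cA_G(S)$ is the full subcategory of $\cA_G^{\dR}\otimes\Dmod(S)$ consisting of the objects all of whose components in this limit lie in $\Shv$.

The functor $b\mapsto b*W$ on $\cA_G^{\dR}$ has the continuous right adjoint $C(K)=\Loc^R(\hat K)$. Since $\cA_G^{\dR}$ is rigid, $\Loc^R$ and $C$ are $\cA_G^{\dR}$-linear. In particular, $\Loc^R\Loc(b)\iso R\cdot b$. We keep the same notation for these functors tensored with $\Dmod(S)$.

\begin{Lm}
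\label{Lm_C}
The functor $C$ sends $\Shv(\Bun_G\times S)$ to $\cA_G(S)$. In particular, $R=C(W)$ lies in $\cA_G$.
\end{Lm}
\begin{proof}
Let $c:\Dmod(\Bun_G\times S')\to\Dmod(S')$ be the right adjoint to $F\mapsto W\boxtimes F$. By adjunction, the multiplicity space of $V$ in the component of $C(K)$ on $X^J\times S$ is $c(\Hr_G(V^*,K))$, up to a shift. So it suffices to show that $c$ preserves $\Shv$. Since $W$ is compact, it lies in the thick subcategory generated by the objects $u_!F$, where $u$ is a chart and $F$ is constructible. With $u_!F$ in place of $W$, the functor $c$ becomes $K\mapsto\pr_*(\DD F\otimes^!u^!K)$. This preserves $\Shv$.
\end{proof}

By D1) and D2), the functor $b\mapsto b*W$ is fully faithful on $\cQ_G(S)$.

\sssec{} Let $t_1\to\mathbf 1$ correspond under D4) to the map from the structure sheaf of $(0\times_{\check{\mathfrak g}}0)/\check G$ to its $\mathrm H^0$. Let $\tau$ be its cone. It has cohomology $\wedge^j\check{\mathfrak g}^*$ in degree $-j-1$ for $j\ge1$, and no other cohomology.

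The object $t_n$ is an extension of the objects $\tau^{*i}*t_1$ for $i<n$. So $t_n*K$ and $t*K$ are of the form $\cF*W$ for any $D$-module $K$. If $K$ is compact, then $\hat K$ is placed in degrees $\le d$ for some $d$. The functor $V_x*$ corresponds to the tensor product with a vector bundle. So by (F), $(\tau^{*n}*K)^{\wedge}$ is placed in degrees $\le d-2n$, and the colimit of these complexes is zero. Hence $(t*K)^\wedge\iso\hat K$, first for compact $K$ and then for all $K$. We conclude that
\begin{equation}
\label{t_proj}
t*K\iso\hat K*W\iso C(K)*W,
\end{equation}
compatibly with the maps to $K$. Besides, if $\hat K=0$ then $(t_n*K)^\wedge=0$ by (F), and so $t_n*K=0$.

\sssec{} Set $a=C(\delta)$, where $C$ is applied along the first factor. It lies in $\cQ_G(\Bun_G)$ by Lemma~\ref{Lm_C}. Property U1) follows from D1).

The functor $\Hl_G(V,\cdot)$ along the second factor and the functor $\Hr_G(V,\cdot)$ along the first take the same value on $\delta$, naturally and compatibly with iteration. This value is the $!$-direct image of the Satake sheaf from the Hecke stack. Apply $C$ along the first factor. It commutes with the former functor, and by linearity it turns the latter into multiplication by $\cE_V$. This gives U2). (For $D$-modules, naturality refers to the $!$-inverse images under $X^J\to X^I$. On $\cE_V$ and on the values of the Hecke functors, they agree with the $*$-inverse images up to the usual shift.)

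By (\ref{t_proj}), $a*W\iso t*\delta$. Pairing with $K$ gives U3). Since $b\mapsto b*W$ is fully faithful on $\cQ_G(S)$, it follows that $L\iso C$ on $\Shv(\Bun_G\times S)$. Now U4) follows from the previous paragraph, and U6) from $C(W)=R$.

Finally, the continuous fully faithful functor $b\mapsto b*W$ sends $L(t_n*\delta_U)$ to $t_n*\delta_U$. The latter is compact, because each $V_x*$ has the continuous right adjoint $V^*_x*$. So $L(t_n*\delta_U)$ is compact in $\cQ_G(U)$. The objects $R\cdot b$ with $b$ elementary are compact generators of $\cQ_G(U)$. This gives U5) for every chart. \qed

\ssec{Proof of Proposition~\ref{Pp_U} in characteristic $p$}
\label{Sect_nearby}

\sssec{} Let $\mathbf O$ be the integral closure of the ring of Witt vectors of $k$ in an algebraic closure of its fraction field. This is a valuation ring with residue field $k$, and we identify its fraction field with $\CC$. Lift $X$, $x$, $\Omega^{1/2}$ and $G$, and choose an atlas of $\Bun_G$ over $\mathbf O$. Write $j$ and $i$ for the inclusions of the generic and the special fibre. The nearby cycles functor is $\Psi=i^*j_*$. It is t-exact and preserves constructibility.

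Call an object $K$ over $\mathbf O$ \emph{acyclic} if $K\to j_*j^*K$ is an isomorphism. By (\cite{HS}, Theorem~4.1), on a separated scheme of finite presentation $j_*$ identifies the constructible complexes on the generic fibre with the complexes that are universally locally acyclic (ULA) over $\mathbf O$. So acyclic objects are stable under colimits, smooth inverse images, proper direct images and exterior products. Also, if $K$ on $S$ is acyclic and $K'$ on $Y\to S$ is ULA over $S$, then $K\otimes K'$ is acyclic.

The functors $j^*$, $j_*$, $i^*$ commute with the transition functors in (\ref{def_A}). So they extend to $\cA_G(S)$, and so do $\Psi$ and the notion of acyclicity. In all these categories,
\begin{itemize}
\item[(A)] $j^*$ is an equivalence from the acyclic objects to the objects on the generic fibre.
\end{itemize}

We use the acyclicity theorems of Gaitsgory and Raskin (\cite{GR}, Sections~5--7): \emph{the Satake sheaves are ULA over $X^I$, and the objects $\delta$ and $W$ are ULA over the base.} It follows that the Hecke functors, the products, the action $*$, and the convolution with acyclic objects of the Satake category preserve acyclicity. So does $\kappa^*$. Hence all of them commute with $\Psi$.

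In particular, $\Psi$ is symmetric monoidal on $\cA_G$, so it preserves idempotent algebras. A local system $\sigma$ on $X$ extends uniquely over $\mathbf O$, and $\ev_\sigma$ commutes with $\Psi$. Over $\CC$, $\ev_\sigma(b)$ is the fibre of $\Loc(b)$ at $\sigma$. So $\ev_\sigma(R)\iso\Qlb$. This justifies the claims of Section~\ref{Sect_R}.

The pairing $\pair{\cdot}{\cdot}$ commutes with $j^*$ and $i^*$ by base change. In general it does not preserve acyclicity.

\sssec{} Extend $R$, $a$ and $\tau$ from the generic fibre by $j_*$, and define them over $k$ by applying $i^*$. Since $\Psi$ is t-exact, $\tau$ stays in degrees $\le-2$. By (A), the isomorphisms of U2) extend over $\mathbf O$ together with all their compatibilities. So do the isomorphisms
$$
\delta\iso R*\delta,\qquad a\iso R\cdot a,\qquad a*W\iso t*\delta,
$$
$$
t*\Hr_G(V,W)\iso\Hr_G(V,W),\qquad t_n*t*\delta\iso t_n*\delta,\qquad L(t*\delta)\iso L(\delta).
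$$
Indeed, all the objects here are acyclic. For the last isomorphism, note that $L(\delta)=a$, and $L(t*\delta)$ is obtained from $a$ by the transposed convolution with $t$.

Restrict these isomorphisms to the special fibre. Pairing with $K$ gives U1), U3) and the second half of U4). The first half of U4) follows from the fourth isomorphism, as $t*$ commutes with colimits and with $\pr_!(F\otimes\cdot)$. The object $L(t_n*\delta)$ is also acyclic, and $\Psi$ preserves the objects $R\cdot b$ with $b$ elementary. This gives U5).

It remains to prove U6). Consider $L(W)$ over $\mathbf O$. We do not claim that it is acyclic. Its generic fibre is $R$, so by adjunction we get a map $L(W)\to R$ over $\mathbf O$. The induced map $L(W)*W\to R*W$ is an isomorphism on the generic fibre. Its target is acyclic. So is its source, because
$$
L(W)*W\iso\pair{a*W}{W}\iso\pair{t*\delta}{W}\iso t*W.
$$
By (A) this map is an isomorphism. Now apply $i^*$. \qed

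\ssec{Proof of Theorem~\ref{Thm_spectral}}

\sssec{} Part i) is U1). From U2) and (\ref{taut}) we get, as in (\ref{linear_F}), functorial isomorphisms
\begin{equation}
\label{linear_L}
L(b*K)\iso b\cdot L(K).
\end{equation}

By U3), $t*K$ is tempered. Let $K'$ be the cone of $t*K\to K$. By U4), $t*K'=0$. If $K''$ is tempered then $t*K''\iso K''$, so any map $K''\to K'$ factors through $t*K'=0$. Thus
\begin{equation}
\label{temp}
K^{\temp}\iso t*K\iso L(K)*W,\qquad L(K^{\temp})\iso L(K)
\end{equation}
for all $K\in\Shv(\Bun_G\times S)$.

\sssec{Proof of ii)} Set $e=L(W)$, and let $e'$ be the cone of the map $e\to R$ from U6). Then $e'*W=0$. By (\ref{linear_L}),
$$
e'\cdot e\iso L(e'*W)=0.
$$

We claim that $e$ is dualizable in $\cQ_G$. Since $W$ is compact and $W\iso\colim t_n*W$, it is a retract of $t_n*W$ for some $n$. So $e$ is a retract of $L(t_n*W)$. Further, $W$ lies in the thick subcategory generated by the objects $u_!F$, where $u:U\to\Bun_G$ is in our atlas and $F$ is constructible. One has
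$$
L(t_n*u_!F)\iso\pr_!(F\otimes L(t_n*\delta_U)),
$$
where $\pr:U\to\Spec k$. The functor $\pr_!(F\otimes\cdot)$ preserves the objects $R\cdot b$ with $b$ elementary. These objects are dualizable in $\cQ_G$, so the claim follows from U5).

Hence $e'$ is dualizable as well. Its dual $e'^\vee$ is a retract of $e'^\vee\cdot e'\cdot e'^\vee$, so $e'^\vee\cdot e=0$. Therefore
$$
\Hom(e',e[1])\iso\Hom(R,e'^\vee\cdot e[1])=0,
$$
and $R\iso e\oplus e'$. Set $e_G=e$ and $e'_G=e'$. As $e\cdot e'=0$, the category $\cQ_G$ is the product of $e\cdot\cQ_G$ and $e'\cdot\cQ_G$.

By (\ref{linear_L}), $L(b*W)\iso b\cdot e$. By (\ref{temp}), $L(K)*W\iso K$ for tempered $K$. So $L$ and $b\mapsto b*W$ are mutually inverse equivalences between $\Shv(\Bun_G)^{\temp}$ and $e\cdot\cQ_G$.

\sssec{Proof of iii)} In view of U2) and (\ref{temp}), only full faithfulness remains. Let $K,K'$ be compact. By ii), $\RHom(L(K),L(K'))\iso\RHom(t*K,K')$. So we must show that
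\begin{equation}
\label{lim}
\lim_n\RHom(\tau^{*n}*K,K')=0.
\end{equation}

The complex $V_x*\delta$ is the $!$-direct image of a sheaf on a bounded part of the Hecke stack at $x$. This sheaf is perverse up to a shift independent of $V$. The map from that stack to $\Bun_G\times\Bun_G$ is affine, since it classifies isomorphisms of two given torsors over $X-x$ with a bounded pole. By Artin's theorem, $V_x*\delta$ is bounded below uniformly in $V$.

Write $K$ and $K'$ in terms of the generators $u_!F$, and use $V_x*K'\iso\pair{V_x*\delta}{K'}$. We find an integer $d$ such that $\RHom(K,V_x*K')$ is placed in degrees $\ge-d$ for all representations $V$. The right adjoint of $V_x*$ is $V^*_x*$. So by (F), the $n$-th term in (\ref{lim}) is placed in degrees $\ge 2n-d$. This proves (\ref{lim}).

\begin{Lm}
\label{Lm_points}
Assume that $k$ has characteristic $p$.
\begin{itemize}
\item[1)] One has $\ev_{\triv}(e_G)\ne0$. If $p$ is large for $G$, then $\ev_\sigma(e_G)\neq0$ for all $\sigma$.
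\item[2)] Let $e''$ be a nonzero direct summand of $e_G$. If the center of $G$ is connected, then $e''=e_G$. If $p$ is large for $G$, then $\ev_\sigma(e'')\ne0$ for some $\sigma$.
\end{itemize}
\end{Lm}
\begin{proof}
1) Suppose that $K\in\Shv(\Bun_G)$ satisfies $K^{\temp}\ne0$, and $b*K\iso\ev_\sigma(b)\otimes K$ for all $b\in\cA_G$. Then
$$
0\ne L(K)\iso e_G\cdot L(K)\iso\ev_\sigma(e_G)\otimes L(K),
$$
so $\ev_\sigma(e_G)\neq0$. For $\sigma=\triv$ such a $K$ is given by Proposition~\ref{Pp_Eis}.

For large $p$, the main theorem of \cite{O} says that the functor
$$
\Shv_{\Nilp}(\Bun_G)\to\IndCoh_{\Nilp}(\LocSys^{restr}_{\check G})
$$
of \cite{GR} is an equivalence. This functor respects the Hecke action, and it turns $\RHom(W,\cdot)$ into global sections (\cite{GR}, Section~1.2). Let $K$ correspond to the skyscraper at $\sigma$. It has the required eigen-property. Also $\RHom(W,K)\ne0$, so $K^{\temp}\ne0$.

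\smallskip\noindent
2) Let $Z$ be the center of $G$. By Theorem~\ref{Thm_spectral} ii) and Proposition~\ref{Pp_End}, the commutative algebra $\End(e_G)\iso\End(W)$ has dimension $|\pi_0(Z)|$. This settles the case of connected $Z$.

Let $p$ be large. Let $G'$ be the simply connected cover of the derived group of $\check G$, and $A$ the kernel of this cover. Then $|\pi_0(Z)|\le|A|$. On the generic fibre, the local systems of topological type $z\in A$ form an open and closed substack of $\LocSys_{\check G}$. Applying $\Loc^R$ and $\Psi$, we get mutually orthogonal direct summands $R_z$ of $R$.

We claim that for each $z$ there is a local system $\sigma_z$ on $X$ with $\ev_{\sigma_z}(R_z)\neq0$. Let $w$ be a lift of a Coxeter element to the Tits group of $G'$. The map $s\mapsto[w,s]$ is an isogeny of the maximal torus, whose degree is the order of the center of $G'$. Choose $s$ with $[w,s]=z$. The group generated by $w$ and $s$ is finite, and every prime dividing its order divides the order of the Weyl group. So its order is prime to $p$. Send the first pair of standard generators of the fundamental group of the complex curve to the images of $w,s$ in $\check G$, and the other generators to $1$. This defines a local system of type $z$. Its monodromy has order prime to $p$, so it comes from $X$ by Grothendieck's specialization theorem. The claim follows.

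By 1), $\ev_{\sigma_z}(e_G\cdot R_z)\ne0$. So the $e_G\cdot R_z$ give $|A|$ nonzero orthogonal idempotents in an algebra of dimension at most $|A|$. They form a basis of it, and $e''$ contains one of them.
\end{proof}

\sssec{Proof of iv)} For $k=\CC$ use U6). In characteristic $p$, the summand $e_G$ has the stated property by Lemma~\ref{Lm_points} 1). Let $R=e_1\oplus e_2$, where $e_1$ also has this property. Since $\ev_\sigma(R)\iso\Qlb$, the summand $e_G\cdot e_2$ of $e_G$ vanishes at $\triv$ (resp., at every $\sigma$). By Lemma~\ref{Lm_points} it is zero. So $e_G$ is a summand of $e_1$. \qed

\ssec{Proof of Theorem~\ref{Thm_kernel}}

\sssec{} Apply the functor $b\mapsto\kappa^*b*W_G$ to the isomorphisms U2) for $H$. By (\ref{taut}), we get a Hecke property of $\cM_\kappa$. By definition,
\begin{equation}
\label{F_formula}
F_G(K)\iso\kappa^*L(K)*W_G.
\end{equation}
In this subsection $L$, $\delta$, $\tau$ and $t_n$ refer to the group $H$.

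In characteristic $p$, the complex $\cM_\kappa$ is obtained by applying $\Psi$ to the corresponding complex over $\CC$. The functor $\Psi$ is t-exact and preserves constructibility. So it suffices to prove i) for $k=\CC$.

Let $k=\CC$, and let $f:\LocSys_{\check G}\to\LocSys_{\check H}$ be induced by $\kappa$. Then $\Loc\,\kappa^*\iso f^*\Loc$, so (\ref{F_formula}) reads
\begin{equation}
\label{M_spectral}
F_G(K)\iso f^*\hat K*W_G,\qquad\cM_\kappa\iso F_G(\delta).
\end{equation}

\begin{Lm}
\label{Lm_bound}
Let $k=\CC$, and let $U\to\Bun_H$, $U'\to\Bun_G$ be charts. There is an integer $d$ such that, for every representation $V$ of $\check H$, the restriction of $F_G(V_x*\delta_U)$ to $U'\times U$ is placed in degrees $\le d$.
\end{Lm}
\begin{proof}
The object $\delta_U$ is the $!$-direct image of the constant sheaf under the graph $U\to\Bun_H\times U$. So it is compact in $\Dmod(\Bun_H)\otimes\Dmod(U)$. By D2), $\LL_H(\delta_U)$ lies in the thick subcategory generated by the objects $N\boxtimes M$. Here $N$ is a coherent complex on $\LocSys_{\check H}$, and $M$ is a coherent complex of $D$-modules on $U$. Likewise, for the group $G$, the object $\LL_G(\delta_{U'})$ lies in the thick subcategory generated by similar objects $N'\boxtimes M'$.

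For $K\in\Dmod(\Bun_G)$ and $M''\in\Dmod(U')$ one has
$$
\RHom(\delta_{U'},K\boxtimes M'')\iso\RG_{\dR}(U',K|_{U'}\otimes^!M'').
$$
So, under the Verdier self-duality of $\Dmod(U')$, the restriction functor $K\mapsto K|_{U'}$ corresponds to $\RHom(\delta_{U'},\cdot)$. It follows that the functor $\cF\mapsto(\cF*W_G)|_{U'}$ lies in the thick subcategory generated by the functors
$$
\cF\mapsto\RHom_{\IndCoh}(N',\cF)\otimes\DD M'\iso\RG(\LocSys_{\check G},N'^\vee\otimes\cF)\otimes\DD M'.
$$
Here $N'^\vee=R\mathcal Hom(N',\cO)$ is coherent, since a quasi-smooth stack is Gorenstein. The displayed isomorphism is clear for perfect $\cF$, and both sides are continuous in $\cF$.

The existence of a bound uniform in $V$ is stable under cones, shifts and retracts. So it suffices to find such a bound for
$$
\RG\big(\LocSys_{\check G},N'^\vee\otimes f^*(V_x\otimes N)\big)\otimes(\DD M'\boxtimes M),
$$
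where $V_x$ now denotes the tautological vector bundle. The functor $f^*$ is right t-exact, and the tensor product with $V_x$ is t-exact. So the bound follows from D3).
\end{proof}

\sssec{End of the proof of i)} Consider the distinguished triangle
$$
F_G(t_n*\delta_U)\to\cM_\kappa|_{\Bun_G\times U}\to F_G(\tau^{*n}*\delta_U).
$$
One has $\Loc(\kappa^*R_H)\iso f^*\cO\iso\cO$, that is,
\begin{equation}
\label{RR}
R_G\iso R_G\cdot\kappa^*R_H.
\end{equation}
By U5), (\ref{F_formula}) and (\ref{RR}), the first term of the triangle lies in the thick subcategory generated by the objects $\kappa^*b*W_G$ with $b$ elementary. So its restriction to $U'\times U$ is bounded and constructible. By (F) and Lemma~\ref{Lm_bound}, the restriction of the third term is placed in degrees $\le d-2n$.

Taking $n=1$, we see that $\cM_\kappa$ is bounded above on $U'\times U$. Taking $n$ large, we see that each of its cohomology sheaves is constructible.

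\sssec{Proof of ii)} Now let $k$ be arbitrary. The isomorphism (\ref{RR}) persists in characteristic $p$, by applying $\Psi$. It gives
$$
e_G\iso(e_G\cdot\kappa^*e_H)\oplus(e_G\cdot\kappa^*e'_H).
$$
We claim that the second summand $e''$ is zero. If $k=\CC$ then $e'_H=0$. In characteristic $p$ one has
$$
\ev_\sigma(e'')\iso\ev_\sigma(e_G)\otimes\ev_{\kappa\sigma}(e'_H).
$$
Apply Lemma~\ref{Lm_points} 1) to $H$. It shows that this vanishes for $\sigma=\triv$, and for all $\sigma$ if $p$ is large for $H$. In either of the two remaining cases, the same lemma applied to $G$ then gives $e''=0$.

Thus $e_G\cdot\kappa^*e_H\iso e_G$. By (\ref{F_formula}),
$$
F_G(W_H)\iso\kappa^*e_H*W_G\iso W_G.
$$
The other assertions of ii) follow from (\ref{F_formula}) and (\ref{temp}).

\sssec{Proof of iii) and iv)} By (\ref{temp}), (\ref{linear_F}) and (\ref{F_formula}),
$$
F'_G(K^{\temp})\iso F'_G(L(K)*W_H)\iso\kappa^*L(K)*W_G\iso F_G(K).
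$$
For the uniqueness, take $K=\delta$ and use $\cM'\iso F'_G(\delta)$. Finally,
$$
\pair{\cM_\kappa}{\cM_{\kappa'}}\iso F_G(\kappa'^*a_{H'}*W_H)\iso\kappa^*\kappa'^*a_{H'}*W_G=\cM_{\kappa'\kappa}.
$$
Theorem~\ref{Thm_kernel} is proved. \qed

\appendix
\section{Calculations with unstable torsors}
\label{App}

\ssec{} Here $k$ has characteristic $p$. A $B$-torsor has degree $\lambda$ if, for every weight $\omega$, the associated line bundle has degree $\pair{\lambda}{\omega}$. Let $\Bunb_B^\lambda\to\Bun_G$ be the Drinfeld compactification of $\Bun_B^\lambda$ \cite{BG}. It is proper. Call $\lambda$ \emph{regular dominant} if it is positive on all simple roots. The next lemma is a standard part of Harder--Narasimhan theory.

\begin{Lm}
\label{Lm_HN}
Let a $G$-torsor $\cF$ have a $B$-structure of regular dominant degree $\lambda$. If $\Bunb_B^\mu$ has a point over $\cF$, then $\pair{\lambda-\mu}{\omega}\ge0$ for all dominant weights $\omega$. If $\mu=\lambda$, this point is the given $B$-structure.
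\end{Lm}
\begin{proof}
Consider the vector bundle attached to $\cF$ and the Weyl module of highest weight $\omega$. It has a line subbundle of degree $\pair{\lambda}{\omega}$, and the quotient is filtered by line bundles of strictly smaller degree. So every invertible subsheaf has degree at most $\pair\lambda\omega$, with equality only for this subbundle.
\end{proof}

So for regular dominant $\lambda$, the stack $\Bun_B^\lambda$ is finite and radicial over an open substack of $\Bun_G$. This open substack is the complement to the image of $\Bunb^\lambda_B-\Bun_B^\lambda$. Hence the $!$-direct image under $\Bun_B^\lambda\to\Bun_G$ is fully faithful.

\begin{Pp}
\label{Pp_End}
The algebra of endomorphisms of $W$ of degree zero has dimension $|\pi_0(Z)|$, where $Z$ is the center of $G$.
\end{Pp}
\begin{proof}
The stack $\Bun_N^\Omega/T$ is closed in some $\Bun_B^\lambda$, and $\lambda$ is regular dominant because the genus is at least $2$. So the $!$-direct image under $\Bun_N^\Omega/T\to\Bun_G$ is fully faithful. The map $\Bun_N^\Omega/T\to\bA^r/T$ is a tower of torsors under vector bundle stacks. So the inverse image under it is fully faithful too.

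By base change, $W$ therefore has the same endomorphisms as the $!$-direct image of $\cL_\psi$ under $\bA^r\to\bA^r/T$. Up to a shift, the Fourier transform of the latter is the $!$-direct image of $\Qlb$ from a point of the open $T$-orbit in the dual space. The stabilizer of this point is $Z$. So, for $s:\Spec k\to B(Z)$, we get
$$
\RHom(W,W)\iso\RHom(s_!\Qlb,s_!\Qlb).
$$
This complex is the homology of $Z$.
\end{proof}

\begin{Pp}
\label{Pp_Eis}
There is $K\in\Shv(\Bun_G)$ such that $K^{\temp}\ne0$, and $b*K\iso\ev_{\triv}(b)\otimes K$ for all $b\in\cA_G$.
\end{Pp}
\begin{proof}
Let $K^\lambda$ be the direct image of the intersection cohomology sheaf of $\Bunb_B^\lambda$, and let $K=\oplus_\lambda K^\lambda$. By (\cite{BG}, Sections~2.1 and 3.1), $K$ is a Hecke eigen-sheaf for the trivial local system. The isomorphisms of \emph{loc.cit.} are direct images of isomorphisms between perverse sheaves on the versions of $\Bunb_B$ with poles, and are compatible with tensor products. So there are no higher coherences to check, and they are natural in our sense (cf. also \cite{FH}). This gives the second assertion.

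By U4) and (\ref{temp}), $t_1*K^{\temp}\iso t_1*K$. So it suffices to show that $t_1*K^\lambda\ne0$ for some $\lambda$. Note that $t_1\neq 0$, since $\tau$ is placed in degrees $\le -2$.

Let $\cF$ be induced from a $T$-torsor $\cF_T$. Let $\Gr$ be the affine Grassmannian of modifications $\cF'$ of $\cF$ at $x$. The stalk of $t_1*K^\lambda$ at $\cF$ is $\RG_c(\Gr,\cS\otimes K^\lambda)$. Here $\cS$ is a nonzero equivariant complex supported on finitely many orbits $\Gr^\mu$, and it does not depend on $\cF$.

Each $\cF'$ inherits a $B$-structure, of some degree $\deg\cF_T+\nu$. The locus with a given $\nu$ is a semi-infinite orbit $S^\nu$. Label the orbits by dominant coweights in such a way that $\Gr^\mu$ meets $S^\nu$ exactly when $\nu$ is a weight of $V^\mu$. The degree can only increase under specialization. So $\Gr^\mu\cap S^\mu$ is the closed one among these intersections, which is a single point \cite{MV}.

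Among the $\mu$ with $\cS|_{\Gr^\mu}\ne0$, choose one for which $\dim\Gr^\mu$ is maximal. Take $\lambda$ sufficiently dominant, and $\deg\cF_T=\lambda-\mu$. Let $\cF'\in\Gr^{\mu'}\cap S^\nu$ be a point at which both $\cS$ and $K^\lambda$ have nonzero stalks. The degree $\lambda-\mu+\nu$ is regular dominant. So by Lemma~\ref{Lm_HN}, $\nu-\mu$ is a nonnegative rational combination of simple coroots. So is $\mu'-\nu$. The maximality of $\mu$ forces $\mu'=\nu=\mu$.

Thus $\cS\otimes K^\lambda$ is supported at the point $\Gr^\mu\cap S^\mu$. By Lemma~\ref{Lm_HN}, the fibre of $\Bunb_B^\lambda$ over it is a single point of $\Bun_B^\lambda$. So the stalk of $K^\lambda$ there is one-dimensional, and the stalk of $t_1*K^\lambda$ at $\cF$ is nonzero.
\end{proof}

\end{document}
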